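# Meyer's theorem in every locally compact group, up to a bounded cocycle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a structure theorem for approximate lattices in an arbitrary second countable locally compact group $G$. Up to commensurability, each one is obtained by cut-and-project from a lattice in a product whose multiplication is twisted by a bounded continuous 2-cocycle. The cocycle is defined on a closed subgroup of finite covolume in $G$. Its class vanishes exactly when the approximate lattice is commensurable with a model set. This removes the linearity hypothesis from Machado's structure theorem and laminarity criterion. We also construct non-laminar approximate lattices in automorphism groups of trees, and a connected Lie group that contains approximate lattices but no model set.

## 1. Introduction

Topological groups are locally compact and second countable. Representations are continuous and separable. Haar measures are left Haar measures.

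A symmetric set $\Lambda\subset G$ containing $e$ is an *approximate subgroup* if $\Lambda^2$ is covered by finitely many left translates of $\Lambda$. It is an *approximate lattice* if it is also locally finite and $\Lambda\mathcal F=G$ for a Borel set $\mathcal F$ of finite Haar measure. It is *uniform* if $\mathcal F$ can be taken compact. Two sets are *commensurable* if each is covered by finitely many left translates of the other. An approximate subgroup commensurable with an approximate lattice is again one.

A *model set* is the projection to $G$ of $\widehat\Gamma\cap(G\times W)$. Here $\widehat\Gamma<G\times H$ is a lattice projecting injectively to $G$ and densely to $H$, and $W$ is a compact symmetric neighbourhood of $e$ in $H$. An approximate lattice is *laminar* if it is commensurable with a model set.

### Previously known results

Meyer [Me] proved that approximate lattices in abelian groups are laminar. Björklund and Hartnick [BH] asked which other groups have this property. Machado [Ma1] proved it for amenable groups. Hrushovski [Hr] proved it for semisimple algebraic groups, obtained related results for "abstractly semisimple" groups, and found the first non-laminar example. Machado [Ma3] proved laminarity in any group when the hull of $\Lambda$ carries a proper invariant probability measure.

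The most general structure theorem covering non-laminar approximate lattices is Machado's [Ma2, Theorem 1.2]. It concerns finite products of linear algebraic groups over local fields of characteristic zero. It parametrises approximate lattices by quasi-cocycles of rank one lattices, and detects laminarity by a bounded cohomology class.

In [Ma2, §8], extensions to Lie groups and to positive characteristic are indicated without proof, and the case of general locally compact groups is left open. It is suggested there that uniform approximate lattices in non-linear groups are governed by the bounded cohomology of the ambient group with trivial coefficients. (The abstract of Machado's Newton Institute lecture of November 2025 speaks of an extension of the theory to all locally compact groups, but states no theorem. I know of no written structure theorem in that generality.)

### Twisted schemes

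Let $\sigma$ be an orthogonal representation of a group $G_0$ on a finite-dimensional Euclidean space $V$. Let $\omega:G_0^2\to V$ be a bounded continuous cocycle:
$$\omega(xy,z)+\omega(x,y)=\omega(x,yz)+\sigma(x)\omega(y,z).$$
Assume it is *normalised*, meaning $\omega(e,g)=\omega(g,e)=\omega(g,g^{-1})=0$. Let $H$ be a group that contains $V$ as a closed normal subgroup and acts on it by conjugation through an orthogonal representation $\pi$. The *twisted product* is the group
$$G_0\times_\omega H=\{(g,h):\sigma(g)=\pi(h)\},\qquad (g,h)(x,y)=(gx,\ \omega(g,x)hy).$$
The same formula defines a free, proper, measure-preserving action of this group on the space $G_0\times H$.

**Definition.** A *twisted scheme* over $G$ consists of such data, with $G_0$ a closed subgroup of finite covolume in $G$, and a discrete subgroup $\widehat\Gamma<G_0\times_\omega H$ such that:

* some Borel set of finite measure meets every $\widehat\Gamma$-orbit in $G_0\times H$;
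* $\widehat\Gamma$ projects injectively and densely to $G_0$, and densely to $H/V$.

Its *twisted model sets* are the sets
$$\Lambda(W)=\{g:(g,h)\in\widehat\Gamma\text{ for some }h\in W\},$$
where $W$ is a compact symmetric neighbourhood in $H$ of the closed ball of radius $\sup|\omega|$ in $V$.

Disintegrating along the orbits of the twisted product shows that $\widehat\Gamma$ is a lattice in $G_0\times_\omega H$. When $\sigma$ and $\pi$ are trivial, this is all that the first condition says. The case $V=0$ gives the ordinary model sets (see Lemma 2.1).

For $b:G_0\to V$ put $db(x,y)=b(x)+\sigma(x)b(y)-b(xy)$. We call $b$ a *quasi-cocycle* if it is continuous, $db$ is bounded, and $b(g^{-1})=-\sigma(g)^{-1}b(g)$.

### New results

**Theorem A.** *Let $G$ be any second countable locally compact group.*

1. **Structure.** *Twisted model sets are approximate lattices. Every approximate lattice in $G$ is commensurable with a twisted model set, for which $H$ can be taken to be a connected Lie group.*
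2. **Invariance.** *Suppose that two twisted schemes, with cocycles $\omega_i:G_i^2\to V_i$, have commensurable twisted model sets. Then there are a closed subgroup $G_0$ of finite covolume in both $G_1$ and $G_2$, and a $G_0$-equivariant linear map $\Theta:V_1\to V_2$, such that $[\omega_2]=[\Theta\omega_1]$ in $H^2_{cb}(G_0;V_2)$.*
3. **Laminarity.** *A twisted model set is laminar if and only if $[\omega]=0$ in $H^2_{cb}(G_0;V)$.*
4. **Deformations.** *Given a twisted scheme and a quasi-cocycle $b:G_0\to V$, the set $\widehat\Gamma_b=\{(g,b(g)h):(g,h)\in\widehat\Gamma\}$ defines a twisted scheme with cocycle $\omega-db$. The twisted model sets of $\widehat\Gamma_b$ and $\widehat\Gamma_{b'}$ are commensurable if and only if $b-b'$ is bounded.*

No linearity, compact generation or cocompactness is assumed.

**Corollary B.**

1. *If $H^2_{cb}(G;F)=0$ for every orthogonal representation $F$ on a Hilbert space, then every approximate lattice in $G$ is laminar.*
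2. *Suppose that the quotient of $G$ by a closed amenable normal subgroup is $S_1\times\dots\times S_m$. Here $S_i=\mathbf S_i(k_i)/\mathrm{centre}$, with $k_i$ a local field of any characteristic and $\mathbf S_i$ simply connected, almost $k_i$-simple and isotropic. Suppose that no $S_i$ is a real group of Hermitian type. Then every non-laminar approximate lattice in $G$ is commensurable with one that projects into a lattice of a rank one factor $S_i$.*

**Theorem C.**

1. *For $q\ge2$, the automorphism group of the $2q$-regular tree contains continuum many pairwise incommensurable, non-laminar, uniform approximate lattices.*
2. *There is a connected Lie group $G$ that contains a uniform approximate lattice, although $G\times H$ contains no lattice for any $H$. In particular, $G$ contains no model set.*

The groups in C(1) have no non-trivial closed amenable normal subgroup, and their real continuous bounded cohomology vanishes in positive degrees [BuM]. So the real bounded cohomology of the ambient group does not detect laminarity, and the suggestion of [Ma2, §8] needs the correction given by Theorem A. By C(2), quasi-cocycle deformations of model sets do not suffice in general either.

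For the linear groups treated in [Ma2], the description there is more explicit than ours. It identifies the coefficients arithmetically, treats splitting along Levi subgroups, and needs no exclusion of Hermitian factors. We do not reprove these refinements.

**Method.** Hrushovski attaches to $\Lambda$ a bounded class on a *countable* group $\Gamma<G$, together with a homomorphism from $\Gamma$ to a Lie group $L$. The main new step is that $\Gamma$ acts amenably on $\overline\Gamma\times L$, although it need not be discrete there. The boundary theory of Burger and Monod then splits the class into a continuous class on $\overline\Gamma$ and a continuous class on $L$. The second is absorbed into the group law of the internal space.

## 2. Covolume

The lemmas of this section are in the spirit of [Hr, Appendix A].

**Lemma 2.1.** *Let $D$ be a countable subset of a group $P$, with $e$ isolated in $DD^{-1}$. Suppose $D\mathcal F=P$ for a Borel set $\mathcal F$ of finite measure. Then every closed subgroup $Q\supset D$ is unimodular and has finite covolume in $P$. Moreover $Q=D\mathcal F'$ for a Borel set $\mathcal F'$ of finite Haar measure in $Q$.*

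*Proof.* Choose a relatively compact open neighbourhood $U$ of $e$ with $UU^{-1}\cap DD^{-1}=\{e\}$. For $g\in P$ the sets $d^{-1}Ug$, $d\in D$, are disjoint. Hence for every Borel set $\mathcal E$,
$$\mu(Ug\cap D\mathcal E)\le\sum_{d\in D}\mu(d^{-1}Ug\cap\mathcal E)\le\mu(\mathcal E).\tag{1}$$
In particular $\mu(Ug)\le\mu(\mathcal F)$ for all $g$. The modular function is therefore bounded, so $P$ is unimodular.

Write $P=Q\Sigma$ with $\Sigma$ a Borel transversal. By left $Q$-invariance, $\mu=\mu_Q\otimes m$ for a $\sigma$-finite measure $m$ on $\Sigma$. Each slice $\mathcal F_t=\{x\in Q:xt\in\mathcal F\}$ satisfies $D\mathcal F_t=Q$. By (1) applied in $Q$, we have $\mu_Q(\mathcal F_t)\ge\mu_Q(U\cap Q)>0$. Thus $m$ is finite.

Almost every slice has finite measure. This gives $\mathcal F'$, and the first paragraph then shows that $Q$ is unimodular. By Weil's formula, $m$ is the invariant measure on $Q\backslash P$. ∎

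**Lemma 2.2.** *A quasi-cocycle on a group $P$ that is bounded on an approximate lattice $\Lambda\subset P$ is bounded.*

*Proof.* Use the notation above with $D=\Lambda$. Choose a compact set $C$ with $\mu(\mathcal F\setminus C)<\mu(U)$. By (1) and unimodularity, every set $Ug$ meets $\Lambda C$. So $P=U^{-1}\Lambda C$, and the quasi-cocycle is bounded on each of the three factors. ∎

## 3. Quasi-homomorphisms

Let $A\cong\mathbb R^n$ be a closed normal subgroup of $H$, on which $H$ acts by an orthogonal representation $\pi$. The closed balls $B_r\subset A$ are then invariant under conjugation. We use this constantly. Put $L=H/A$.

In this paper, a *quasi-homomorphism* $f:\Gamma\to(H,A)$ is a map on a countable group such that:

* $f(e)=e$, and the *defect* $\alpha(x,y)=f(xy)f(y)^{-1}f(x)^{-1}$ takes values in some ball $B_k$;
* the induced homomorphism $\rho:\Gamma\to L$ has dense image.

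The defect is a bounded cocycle. For $b:\Gamma\to A$, the pointwise product $bf$ has defect $\alpha-db$. We say that $f$ is *bounded* on a set if the image of that set is relatively compact. We call $f$ *cobounded* if $f(\Gamma)C=H$ for some compact set $C$.

**Lemma 3.1.** *If $C\subset H$ is compact and $W$ is a neighbourhood of $B_k$, then $f^{-1}(C)$ is covered by finitely many left translates of $f^{-1}(W)$.*

*Proof.* Choose an identity neighbourhood $U$ with $B_kU^{-1}U\subset W$, and cover $C$ by finitely many sets $hU$. If $f(x),f(y)\in hU$, then $f(x^{-1}y)\in B_kf(x)^{-1}f(y)\subset W$. ∎

Call $f$ a *quasi-model* of an approximate subgroup $\Lambda\subset\Gamma$ if $f$ is bounded exactly on the sets covered by finitely many left translates of $\Lambda$.

**Hrushovski's theorem** ([Hr, Theorems 4.2 and 5.16]; see also [Ma3, Theorem 2.7]). *Every countable approximate subgroup $\Lambda_0$ is commensurable with an approximate subgroup $\Lambda$ that has a quasi-model $f:\Gamma\to(H,A)$, where $\Lambda\subset\Gamma\le\langle\Lambda_0\rangle$ and $H$ is a Lie group.*

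Our density condition is arranged by replacing $H$ with $\overline{f(\Gamma)A}$. We may also assume that $H$ is connected. Indeed, replace $\Gamma$ by the subgroup $f^{-1}(H^\circ)$, and replace $\Lambda$ by $f^{-1}(W)\cup f^{-1}(W)^{-1}$ for a compact neighbourhood $W\subset H^\circ$ of $B_k$. By Lemma 3.1 the commensurability class does not change.

The next lemma is a version of Schreiber's lemma, close to [Ma3, Lemmas 2.8 and 2.9]. We give a direct proof.

**Lemma 3.2.** *For every quasi-homomorphism $f$ there is an $H$-invariant orthogonal decomposition $A=A'\oplus A''$ such that:*

(a) *$f\bmod A'$ is bounded on every set on which $\rho$ is bounded;*

(b) *$f\bmod A''$ is cobounded, and is bounded on the same sets as $f$;*

(c) *$A'\subset f(\Gamma)C$ for some compact set $C$.*

*Proof.* Put $S=f(\Gamma)$, so that $SS\cup S^{-1}\subset SB_k$. Fix a relatively compact open identity neighbourhood $U$. By density of $\rho(\Gamma)$, the open sets $s^{-1}UB_r$ with $s\in S$ and $r>0$ cover $H$. Hence:

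(∗) For every compact $C$ there is $r$ such that each $c\in C$ satisfies $sc\in UB_r$ for some $s\in S$.

Let $T=\{a\in A:Ua\cap S\ne\emptyset\}$. Suppose that $c\in C$, $a\in A$ and $ca\in SB_k$. Writing $sc=ub$ with $u\in U$ and $b\in B_r$, we get $u(b+a)\in SB_{2k}$. Therefore:

(∗∗) If $c\in C$, $a\in A$ and $ca\in SB_k$, then $\operatorname{dist}(a,T)\le r+2k$.

*The decomposition.* Consider the convex cone
$$\Omega=\{w\in A:\inf_{a\in T}\langle a,w\rangle>-\infty\}.$$
We show that it is an invariant subspace. If $u\in U$, $ua\in S$ and $s\in S$, then $(us)(\pi(s)^{-1}a)=uas\in SB_k$. By (∗∗), $\pi(s)^{-1}T$ lies in a bounded neighbourhood of $T$. Thus $\pi(s)\Omega\subset\Omega$.

The group $\pi(S)$ is dense in the compact group $K=\overline{\pi(H)}$. So $K$ preserves $\overline\Omega$, and hence the relative interior of $\Omega$. By averaging, this relative interior contains a $K$-fixed vector $w_0$.

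If $ua\in S$, then $u^{-1}(-\pi(u)a)=(ua)^{-1}\in SB_k$. By (∗∗), the quantity $\langle-\pi(u)a,w_0\rangle=-\langle a,w_0\rangle$ is bounded below as $a$ ranges over $T$. So $-w_0\in\Omega$. Then $0$ lies in the relative interior of $\Omega$, and $\Omega$ is a $K$-invariant subspace.

Put $A''=\Omega$ and $A'=\Omega^\perp$. The $A''$-component is bounded on $T$. By (∗∗):

(∗∗∗) For every compact $C$, the $A''$-component is bounded on $\{a\in A:Ca\cap S\neq\emptyset\}$.

This gives (a) and the second assertion of (b).

*Coboundedness.* Passing to $H/A''$, we may assume $\Omega=0$. For $h\in H$ let
$$m(h)=\inf\{t:Sh\cap UB_t\ne\emptyset\}<\infty.$$
It suffices to show that $m$ is bounded. Suppose instead that $m(h_j)\to\infty$. Write $s_jh_j=v_ju_j$ with $s_j\in S$, $u_j\in U$, $v_j\in A$ and $m(h_j)\le|v_j|\le m(h_j)+1$. We may assume that $v_j/|v_j|\to w$.

Let $a\in T$, say $ua\in S$ with $u\in U$. Then $(ua)s_jh_j\in U^2B_{|a+v_j|}$. Apply (∗) to $C=\overline{U^2}$ and use $S^3\subset SB_{2k}$. This gives
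$$|v_j|-1\le m(h_j)\le|a+v_j|+r+2k.$$
Letting $j\to\infty$ yields $\langle a,w\rangle\ge-(r+2k+1)$ for all $a\in T$. So the unit vector $w$ lies in $\Omega$, a contradiction.

*Proof of (c).* By (b), each $a\in A'$ can be written $a=sca''$, with $s\in S$, $a''\in A''$ and $c$ in a fixed compact set. Then $s=c^{-1}\cdot\pi(c)(a-a'')$, so $a''$ is bounded by (∗∗∗). ∎

**Lemma 3.3.** *Suppose that $f$ is bounded on every set on which $\rho$ is bounded. Then $[\alpha]=[\rho^*\eta]$ in $H^2_b(\Gamma;A)$ for some bounded continuous cocycle $\eta$ on $L$.*

*Proof.* Take $\varphi\in C_c(H)$ with $\varphi\ge0$ and $\varphi(e)>0$. Let $O$ be the image of $\{\varphi>0\}$ in $L$. Choose $\gamma_i\in\Gamma$ so that the sets $\rho(\gamma_i)O$ form a locally finite cover of $L$, and put $\Phi(h)=\sum_i\varphi(f(\gamma_i)^{-1}h)$. The continuous map
$$h\longmapsto\frac{\int_Aa\,\Phi(ah)\,da}{\int_A\Phi(ah)\,da}\cdot h$$
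is constant on cosets of $A$. So it defines a continuous section $s:L\to H$.

Suppose that $\Phi(af(\gamma))\ne0$. Then $f(\gamma_i)^{-1}af(\gamma)\in\operatorname{supp}\varphi$ for some $i$. Thus $\rho(\gamma_i^{-1}\gamma)$ lies in a fixed compact set, and by hypothesis so does $f(\gamma_i)^{-1}f(\gamma)$. It follows that $|a|$ is uniformly bounded.

Hence $s\circ\rho=bf$ with $b$ bounded. The defect $\eta$ of $s$ is a continuous cocycle with $\rho^*\eta=\alpha-db$. It is bounded because $\rho(\Gamma)$ is dense. ∎

## 4. Splitting the defect

Throughout this section, $\Lambda$ is an approximate lattice in $G$, and $f:\Gamma\to(H,A)$ is a quasi-model with $\Lambda\subset\Gamma\le G$. Put
$$G_0=\overline\Gamma,\qquad P=G_0\times L,\qquad\delta(\gamma)=(\gamma,f(\gamma))\in G_0\times H.$$
Preimages of compact sets under $\delta$ are finite. We embed $\Gamma$ in $P$ by $\gamma\mapsto(\gamma,\rho(\gamma))$ and denote its closure by $M$.

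**Lemma 4.1.** *$G_0$ has finite covolume in $G$, and $M$ has finite covolume in $P$. If $f$ is cobounded, then $G_0\times H=\delta(\Gamma)(\mathcal F_0\times C)$ with $\mathcal F_0$ of finite measure and $C$ compact.*

*Proof.* By Lemma 2.1, $G_0$ has finite covolume, and $G_0=\Lambda\mathcal F_0$ with $\mathcal F_0$ of finite measure.

Suppose that $H=f(\Gamma)C_0$ with $C_0$ compact. Given $(g,h)$, choose $\gamma$ with $h\in f(\gamma)C_0$, and then $\lambda\in\Lambda$ with $\gamma^{-1}g\in\lambda\mathcal F_0$. Then
$$\delta(\gamma\lambda)^{-1}(g,h)\in\mathcal F_0\times B_kf(\Lambda)^{-1}C_0.$$
This proves the last assertion.

For the assertion about $M$ we may assume that $f$ is cobounded, by Lemma 3.2(b). Since $\delta(x)\delta(y)^{-1}\in\delta(xy^{-1})B_k$, the identity is isolated in $\delta(\Gamma)\delta(\Gamma)^{-1}$. Apply Lemma 2.1 to $D=\delta(\Gamma)$ and to the preimage of $M$ in $G_0\times H$. ∎

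The next lemma is the key step. It uses the classical principle that polynomial growth implies amenability.

**Lemma 4.2.** *There are Borel maps $p\mapsto\nu_p^m$ from $P$ to the probability measures on $\Gamma$ such that, for all $x\in\Gamma$ and $p\in P$,*
$$\|\nu^m_{xp}-x\nu^m_p\|_1\to0\qquad(m\to\infty).$$

*Proof.* Choose a Borel section $s:P\to G_0\times H$ and an exhaustion $(C_j)$ of $G_0\times H$ by compact sets. Let $j(p)$ be the least $j$ such that $\Gamma p$ meets the image of $C_j$ in $P$. This function is Borel and $\Gamma$-invariant. For integers $R\ge0$ put
$$J_R(p)=\{\gamma\in\Gamma:\delta(\gamma)^{-1}s(p)\in C_{j(p)}B_R\}.$$
Fix $p$, and write $j=j(p)$ and $N(R)=|J_R(p)|$. The sets $J_R(p)$ increase with $R$ and are eventually non-empty.

Cover $B_R$ by $O((1+R)^n)$ translates $B_1a$. If $\delta(\gamma)^{-1}s(p)$ and $\delta(\gamma')^{-1}s(p)$ both lie in $C_jB_1a$, then $\delta(\gamma^{-1}\gamma')\in C_jB_{2+k}C_j^{-1}$. This confines $\gamma^{-1}\gamma'$ to a finite set independent of $a$ and $R$. Hence $N(R)=O((1+R)^n)$.

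Fix $x\in\Gamma$ and write $s(xp)=\delta(x)s(p)a$ with $a\in A$. Take an integer $c\ge k+|a|$. Then $\delta(x\gamma)^{-1}s(xp)\in\delta(\gamma)^{-1}s(p)B_c$ for *every* $\gamma$. Therefore
$$J_{R-c}(p)\subset x^{-1}J_R(xp)\subset J_{R+c}(p).$$

Let $\mu^R_p$ be the uniform probability measure on $J_R(p)$, or the point mass at $e$ if that set is empty. For large $R$,
$$\|\mu^R_{xp}-x\mu^R_p\|_1\le2\Big(1-\frac{N(R-c)}{N(R+c)}\Big)\le2\log\frac{N(R+c)}{N(R-c)}.$$
Put $\nu^m_p=\frac1m\sum_{R=m+1}^{2m}\mu^R_p$. The logarithms telescope, so for large $m$,
$$\|\nu^m_{xp}-x\nu^m_p\|_1\le\frac{4c}{m}\log N(2m+c).$$
This tends to $0$. ∎

We use the following standard facts. Measure spaces are standard probability spaces with non-singular actions, and $F$ denotes an orthogonal representation on a Hilbert space.

**(B1)** An action of $Q$ on $Z$ is amenable if and only if there is a $Q$-equivariant conditional expectation $L^\infty(Q\times Z)\to L^\infty(Z)$. Amenability passes to closed subgroups and to product actions of product groups [Mo, §5].

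**(B2)** Every group $Q$ has a *strong boundary*. This is an amenable $Q$-space $X$ such that, for every $F$, every equivariant measurable map $X^2\to F$ is essentially constant [BM2, Ka].

**(B3)** If $(Z,\nu)$ is an amenable $Q$-space, then $H^*_{cb}(Q;F)$ is computed by the complex $L^\infty(Z^{*+1};F)^Q$, and also by its alternating subcomplex. The isomorphism is the Poisson transform [Mo, §7.5]. In degree two it is
$$\mathcal Pu(g,g')=\int u\ d(\nu\otimes g\nu\otimes gg'\nu).$$
If $u$ is an alternating cocycle, then $\mathcal Pu$ is a normalised bounded continuous cocycle.

**(B4)** Restriction to a closed subgroup of finite covolume is injective on $H^*_{cb}(Q;F)$ [Mo, §8.6].

Given Lemma 4.2, the next proposition is a form of the product formula of Burger and Monod [BM2]. We include the argument, since our groups need not be compactly generated.

**Proposition 4.3.** *Let $A_0$ be a finite-dimensional orthogonal representation of $L$, regarded as a $\Gamma$-module through $\rho$.*

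(a) *Every class in $H^2_b(\Gamma;A_0)$ has the form $[\omega|_\Gamma+\rho^*\eta]$, where $\eta:L^2\to A_0$ and $\omega:G_0^2\to V$ are normalised bounded continuous cocycles. Here $V\subset A_0$ is an $L$-invariant subspace on which the $\Gamma$-action extends to an orthogonal representation $\sigma$ of $G_0$.*

(b) *Suppose that the $\Gamma$-action on $A_0$ extends continuously to $G_0$. If $[\omega]\in H^2_{cb}(G_0;A_0)$ and $[\eta]\in H^2_{cb}(L;A_0)$ have the same image in $H^2_b(\Gamma;A_0)$, then $[\omega]=0$.*

*Proof.* Let $X$ and $Y$ be strong boundaries of $G_0$ and $L$. Then $Z=X\times Y$ is an amenable $P$-space.

*Step 1: $\Gamma$ acts amenably on $Z$.* Define $\Psi_m:L^\infty(\Gamma\times Z)\to L^\infty(P\times Z)$ by
$$\Psi_m\psi(p,z)=\sum_\gamma\nu^m_p(\gamma)\psi(\gamma,z).$$
These maps are positive, unital and $L^\infty(Z)$-linear. Let $\Psi$ be their pointwise weak-* limit along a non-principal ultrafilter. By Lemma 4.2 and dominated convergence, $\Psi$ is $\Gamma$-equivariant. Compose it with the $P$-equivariant conditional expectation $L^\infty(P\times Z)\to L^\infty(Z)$, and apply (B1).

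*Step 2: equivariant alternating 1-cochains vanish.* By weak-* continuity, every $u\in L^\infty(Z^j;A_0)^\Gamma$ is $M$-equivariant. Put $F=L^2(P/M;A_0)$, with the diagonal action of $P$. The invariant measure on $P/M$ is finite by Lemma 4.1. So
$$(Iu)(z)(pM)=p\cdot u(p^{-1}z)$$
defines an element $Iu\in L^\infty(Z^j;F)^P$. The map $I$ commutes with coboundaries.

By (B2) and Fubini's theorem, a $G_0$-equivariant map $Z^2\to F$ depends only on the $Y$-coordinates. Likewise, an $L$-equivariant one depends only on the $X$-coordinates. So for $w\in L^\infty(Z^2;A_0)^\Gamma$ the map $Iw$ is constant, and hence so is $w$. If $w$ is alternating, then $w=0$.

*Step 3: proof of (a).* By Step 1 and (B3), the class is represented by an alternating $\Gamma$-equivariant cocycle $u$ on $Z^3=X^3\times Y^3$.

Both $X$ and $Z$ are amenable $G_0$-spaces. By (B3), pull-back along $Z\to X$ induces an isomorphism on the cohomology of $G_0$-equivariant cochains. Therefore $Iu=u'+dw$, where $u'$ depends only on $x\in X^3$ and $w:Z^2\to F$ is $G_0$-equivariant. By Step 2, $dw$ depends only on $y\in Y^3$. Evaluating at a typical point of $P/M$ and translating back, we obtain
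$$u(x,y)=u_1(x)+u_2(y)\quad\text{almost everywhere}.$$

Both summands are essentially bounded, because $u$ is. After antisymmetrising, both are alternating. Such a decomposition is unique, since an alternating constant is zero. Hence $u_1$ and $u_2$ are $\Gamma$-equivariant. For the same reason, $du_1+du_2=0$ forces $du_1=du_2=0$. By density, $u_2$ is $L$-equivariant.

Let $V$ be the span of the essential range of $u_1$. It is $\Gamma$-invariant, hence $L$-invariant. The map $v\mapsto\langle v,u_1(\cdot)\rangle$ embeds $V$ in $L^\infty(X^3)$ as a $\Gamma$-module. Its image is finite-dimensional, hence weak-* closed, hence $G_0$-invariant. This defines a continuous representation $\sigma$ of $G_0$ on $V$ extending that of $\Gamma$. By density, $\sigma$ is orthogonal and $u_1$ is $G_0$-equivariant. Take $\omega=\mathcal Pu_1$ and $\eta=\mathcal Pu_2$.

*Step 4: proof of (b).* Represent the two classes by alternating cocycles $u_1$ on $X^3$ and $u_2$ on $Y^3$. By Step 1 and (B3), $u_1-u_2$ is the coboundary of an alternating $\Gamma$-equivariant 1-cochain on $Z^2$. By Step 2, $u_1(x)=u_2(y)$ almost everywhere. So $u_1$ is constant, and hence zero. ∎

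## 5. Proof of Theorem A

In a twisted scheme, $\widehat\Gamma$ is the graph of a quasi-homomorphism $f:\Gamma\to(H,V)$ with defect $\omega|_\Gamma$. We have $\Lambda(W)=f^{-1}(W)$.

### Twisted model sets are approximate lattices

Let $\Lambda=f^{-1}(W)$ and $k=\sup|\omega|$. Normalisation gives $f(\gamma^{-1})=f(\gamma)^{-1}$, so $\Lambda$ is symmetric. By Lemma 3.1, $\Lambda$ is an approximate subgroup with quasi-model $f$, and its commensurability class is independent of $W$. It is locally finite because $\widehat\Gamma$ is closed and discrete in $G_0\times H$.

Cover $G_0$ by open sets $O_1,O_2,\dots$ with $O_iO_i^{-1}\cap\Lambda=\{e\}$. Define inductively
$$\mathcal E_i=O_i\setminus\Lambda(\mathcal E_1\cup\dots\cup\mathcal E_{i-1}),\qquad \mathcal E=\bigcup_i\mathcal E_i.$$
Then $\Lambda\mathcal E=G_0$ and $\mathcal E\mathcal E^{-1}\cap\Lambda=\{e\}$.

Choose an open identity neighbourhood $U\subset H$ with $B_kUU^{-1}\subset W$. If $(\gamma,f(\gamma))$ moves a point of $\mathcal E\times U$ into $\mathcal E\times U$, then $f(\gamma)\in W$ and $\gamma\in\mathcal E\mathcal E^{-1}$, so $\gamma=e$. The $\widehat\Gamma$-translates of $\mathcal E\times U$ are therefore disjoint. As in (1), $\mathcal E\times U$ has finite measure, and hence so does $\mathcal E$.

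Thus $\Lambda$ is an approximate lattice in $G_0$. By Lemma 2.1, $G_0$ is unimodular. Since $G_0$ has finite covolume, $G$ is unimodular too. If $\Sigma$ is a Borel transversal for $G_0\backslash G$, then $\mathcal E\Sigma$ has finite measure and $\Lambda\mathcal E\Sigma=G$.

### Every approximate lattice arises in this way

By Hrushovski's theorem and Lemma 3.2(b), we may assume that $\Lambda$ has a cobounded quasi-model $f:\Gamma\to(H,A)$ with $H$ a connected Lie group. By Proposition 4.3(a), its defect has the form
$$\alpha=\omega|_\Gamma+\rho^*\eta+db,$$
with $b$ bounded and $\omega$ taking values in an $H$-invariant subspace $V\subset A$. Replace $f$ by $bf$. This is again a cobounded quasi-model, and its defect is $\omega|_\Gamma+\rho^*\eta$.

Write $\bar h$ for the image of $h$ in $L$, and define a new multiplication on the space $H$ by
$$h*h'=\eta(\bar h,\bar h')\,hh'.$$
Since $\eta$ is a normalised continuous cocycle, this gives a topological group $H^\eta$. It is an extension of $L$ by $A$, with the same action on $A$. In particular it is a connected Lie group containing $V$ as a closed normal subgroup. We now have
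$$f(xy)=\omega(x,y)*f(x)*f(y),\qquad\sigma(x)=\pi(f(x))|_V.$$
So $\widehat\Gamma=\delta(\Gamma)$ is a subgroup of $G_0\times_\omega H^\eta$. It is discrete, and it projects injectively and densely to $G_0$.

The action of $\delta(\gamma)$ on a point of $G_0\times H^\eta$ differs from the old left multiplication by an element of $B_r$, where $r=\sup|\omega|+\sup|\eta|$. By Lemma 4.1, the set $\mathcal F_0\times CB_r$ meets every orbit, and it has finite measure.

It remains to make the projection to $H^\eta/V$ dense. Replace $H^\eta$ by the closed subgroup $H'=\overline{f(\Gamma)V}$. Then replace $H'$ by its identity component and $\Gamma$ by the preimage of that component, as after Hrushovski's theorem. The result is a quasi-model, relative to $V$, of an approximate lattice commensurable with $\Lambda$, and its defect is the restriction of $\omega$.

This quasi-model is still cobounded. Indeed, $H^\eta=f(\Gamma)*C'$ with $C'$ compact, so $H'=f(\Gamma)*(C'\cap H')$. The compact set $C'\cap H'$ meets finitely many components of $H'$, and each component meets $f(\Gamma)$. So, after enlarging it to absorb the defect, we may take this compact set inside $(H')^\circ$.

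Replace $G_0$ by the closure of the new $\Gamma$ and restrict $\omega$. Lemma 4.1 gives both finite covolume conditions, exactly as above. We obtain a twisted scheme whose twisted model sets are commensurable with $\Lambda$. This proves (1).

### Invariance

The following Goursat-type argument is modelled on [Ma2, §3]. Let $f_i:\Gamma_i\to(H_i,V_i)$ describe the two schemes, with commensurable twisted model sets $\Lambda_i$.

Any two elements $x,y$ of a set $\Lambda_1\cap g\Lambda_2$ satisfy $x^{-1}y\in\Lambda:=\Lambda_1^2\cap\Lambda_2^2$. It follows that $\Lambda$ is an approximate subgroup commensurable with both $\Lambda_i$. Put $\Gamma=\Gamma_1\cap\Gamma_2$ and $G_0=\overline\Gamma$. By Lemma 2.1, $G_0$ has finite covolume in $G_1$ and in $G_2$.

Let $A=V_1\oplus V_2$, let $f=(f_1,f_2)|_\Gamma$, and let $H=\overline{f(\Gamma)A}\le H_1\times H_2$. Then $f$ is a quasi-model of $\Lambda$. Let $A'$ be given by Lemma 3.2.

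We claim that $A'\cap V_2=0$. By Lemma 3.2(c), each $a\in A'\cap V_2$ equals $f(\gamma)c$ with $c$ in a fixed compact set. The map $f_1$ is bounded on the elements $\gamma$ that occur. By commensurability, so is $f_2$. Thus the subspace $A'\cap V_2$ is bounded, which proves the claim.

Hence there is an $H$-equivariant linear projection $p:A\to V_2$ that vanishes on $A'$. It has the form $p(v_1,v_2)=v_2-\Theta v_1$. The map $\Theta$ is $\Gamma$-equivariant, hence $G_0$-equivariant.

The quasi-homomorphism $f\bmod\ker p$ has defect $\omega_2-\Theta\omega_1$. By Lemmas 3.2(a) and 3.3, the class of this defect in $H^2_b(\Gamma;V_2)$ comes from $H^2_{cb}(H/A;V_2)$. Proposition 4.3(b) gives $[\omega_2-\Theta\omega_1]=0$ in $H^2_{cb}(G_0;V_2)$. This proves (2).

### Laminarity

Suppose that the twisted model set is laminar. Apply (2) with $V_1=0$ and $\omega_2=\omega$. Then $[\omega]$ vanishes on a closed subgroup of finite covolume, so it vanishes by (B4).

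Conversely, suppose that $\omega=db$ with $b$ bounded. Then $bf$ is a homomorphism, bounded on the same sets as $f$. As a map into the closure $H'$ of its image, it is a quasi-model with $A=0$. Its graph is discrete, and by Lemma 4.1 it is a lattice in $G\times H'$. The resulting model sets are commensurable with $\Lambda(W)$. This proves (3).

### Deformations

The map $bf$ has defect $\omega-db$, which is a normalised bounded continuous cocycle. The measure-preserving homeomorphism $(x,y)\mapsto(x,b(x)y)$ of $G_0\times H$ takes $\widehat\Gamma$ to $\widehat\Gamma_b$ and intertwines their actions. So $\widehat\Gamma_b$ defines a twisted scheme.

If $b-b'$ is bounded, then $bf$ and $b'f$ are bounded on the same sets, so the twisted model sets are commensurable. Conversely, if they are commensurable, then $bf$ and $b'f$ are both bounded on one approximate lattice of $G_0$. So is $b-b'$, and Lemma 2.2 applies. This proves (4). ∎

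## 6. Proof of Corollary B

Suppose that $\Lambda$ is not laminar. By Theorem A we may assume that it is a twisted model set with $[\omega]\ne0$.

Let $X$ be a strong boundary of $G$. It is an amenable $G_0$-space, so $[\omega]$ is represented by a non-zero alternating cocycle $u:X^3\to V$. Let $F=\operatorname{Ind}_{G_0}^GV$. Since $G_0$ has finite covolume, $x\mapsto(g\mapsto u(g^{-1}x))$ is a non-zero bounded alternating $G$-equivariant cocycle with values in $F$. By (B2) there are no non-zero alternating coboundaries in degree two. So $H^2_{cb}(G;F)\ne0$, which proves (1).

For (2), let $N_i$ be the kernel of $G\to S_i$. Invariance under amenable kernels [Mo, Corollary 7.5.10] and the product formula [BM2, Theorem 14] give
$$H^2_{cb}(G;F)=\bigoplus_iH^2_{cb}(S_i;F^{N_i}).$$
For a non-Hermitian factor of rank at least two, $H^2_{cb}$ vanishes with all separable unitary coefficients, by [MS, Theorem 1.4] and (B4). Hence some rank one factor $S_i$ contributes a non-zero term.

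The closure of the image of $G_0$ in $S_i$ has finite covolume. Such a subgroup is either a lattice or all of $S_i$, by Borel density and [Pr]. In the first case we are done.

In the second case $N_i$ acts ergodically on $G/G_0$. Pointwise inner products of elements of $F^{N_i}$ are then constant, so $\dim F^{N_i}\le\dim V$. Thus $S_i$ acts trivially on $F^{N_i}$. But $H^2_{cb}(S_i;\mathbb R)=0$ for non-Hermitian $S_i$ [BM1, BuM]. This is a contradiction. ∎

## 7. Proof of Theorem C

### Trees

We start from the groups of Leary and Minasyan [LM]. Let $\theta$ be a root of $x^2-x+q$, and put $\mathcal O=\mathbb Z[\theta]\subset\mathbb C$ and $\zeta=\theta/\bar\theta$. Since $\zeta+\bar\zeta=(1-2q)/q$ is not an integer, $\zeta$ is not a root of unity. The HNN extension
$$\Gamma=\langle\mathcal O,t\mid t(\bar\theta a)t^{-1}=\theta a\ \text{ for }a\in\mathcal O\rangle$$
acts vertex-transitively on its $2q$-regular Bass–Serre tree $\mathcal T$. The base vertex $o$ has stabiliser $\mathcal O$.

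Let $H=\mathbb C\rtimes SO(2)$. Define a homomorphism $f:\Gamma\to H$ by sending $\mathcal O$ to translations and $t$ to multiplication by $\zeta$. The kernel of the action on $\mathcal T$ is a subgroup of $\mathcal O$ invariant under multiplication by $\zeta$, so it is trivial. Since $f(\mathcal O)$ is a cocompact lattice in $H$, the graph of $f$ is a cocompact lattice in $\operatorname{Aut}(\mathcal T)\times H$. By Lemma 2.1, $G_0=\overline\Gamma$ has finite covolume in $\operatorname{Aut}(\mathcal T)$.

The exponent sum of $t$ gives a height function on vertices. Each vertex has $q$ neighbours above it and $q$ below it. Each $g\in G_0$ shifts heights by an integer $n(g)$. Put $\sigma(g)=\zeta^{n(g)}$. We obtain a twisted scheme with $V=\mathbb C$ and $\omega=0$.

We deform it by a counting function in the style of Brooks. For vertices $x,y$, consider the subpaths of the oriented geodesic $[x,y]$ whose successive heights have the form $m,m+1,m+2,m+1$. Let $c_+(x,y)$ be the sum of $\zeta^m$ over these subpaths, and put
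$$c(x,y)=c_+(x,y)-c_+(y,x).$$
Then $c$ is antisymmetric and $c(gx,gy)=\sigma(g)c(x,y)$. The sum $c(x,y)+c(y,z)+c(z,x)$ is uniformly bounded, since all terms cancel except those from subpaths through the centre of the tripod. So $b(g)=c(o,go)$ is a quasi-cocycle on $G_0$.

Since $q\ge2$, there is a geodesic starting at $o$ whose heights run $j$ times through the loop
$$0,1,2,1,2,3,2,1,0.$$
Its endpoint is $\gamma_jo$ for some $\gamma_j\in\Gamma\cap\ker n$, and
$$b(\gamma_j)=j(1+\zeta)-j\zeta=j.$$

A continuous 1-cocycle $G_0\to V$ restricts to a homomorphism on $\ker n$. It therefore vanishes on the compact vertex stabilisers. Hence it vanishes on $\Gamma\cap\ker n$, which is generated by the conjugates of $\mathcal O$. So $b$ is not at bounded distance from a continuous 1-cocycle. That is, $[db]\ne0$.

For $z\in\mathbb C$ and $R$ large in terms of $z$, put
$$\Lambda_z=\{\gamma\in\Gamma:|f(\gamma)(0)+z\,b(\gamma)|\le R\}.$$
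By Theorem A these are pairwise incommensurable approximate lattices in $\operatorname{Aut}(\mathcal T)$, and they are non-laminar for $z\neq0$.

On a coset $\gamma\mathcal O$ the function $b$ is constant, while $f(\cdot)(0)$ runs through an isometric copy of $\mathcal O$. So $\Lambda_zo$ contains every vertex, and $\Lambda_z$ is uniform. This proves (1).

### A Lie group without model sets

Central extensions of Hermitian groups are mentioned as a source of non-laminar examples in [Ma2, §8]. We choose one for which no laminar example exists.

Let $\widetilde S$ be the universal cover of $S=\mathrm{Sp}_4(\mathbb R)$, and let $z$ generate the kernel of $\widetilde S\to S$. The group $\widetilde S$ has property (T) [BHV, §1.7]. It carries a continuous real quasimorphism $\varphi$ with $\varphi(x^{-1})=-\varphi(x)$ and $\varphi(zx)=\varphi(x)+1$ [BG]. Put
$$G=(\widetilde S\times\widetilde S\times\mathbb R)/N,\qquad N=\{(z^{-m},z^{-n},m+n\sqrt2):m,n\in\mathbb Z\}.$$
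The map $(x,y,t)\mapsto(\bar x,\bar y,\ t+\varphi(x)+\sqrt2\,\varphi(y))$ induces a homeomorphism $G\to S^2\times\mathbb R$.

Let $\Gamma_0<S$ be a cocompact lattice, with preimage $\widetilde\Gamma_0<\widetilde S$. For large $R$, let $\Lambda$ be the image in $G$ of
$$\{(x,y,0):x,y\in\widetilde\Gamma_0,\ |\varphi(y)|\le R\}.$$
By Lemma 3.1 it is an approximate subgroup. A compact subset of $G$ allows finitely many pairs $(\bar x,\bar y)$, then finitely many $y$, and then finitely many $x$. So $\Lambda$ is locally finite. It projects onto $\Gamma_0^2$, and it is invariant under the central element $(z,e,0)\equiv(e,e,1)$. So it is a uniform approximate lattice.

Suppose that $G\times H$ contains a lattice. Its preimage $\Delta$ is a lattice in $P=\widetilde S^2\times\mathbb R\times H$, and it contains the central subgroup $N$. Choose a $\mathbb Q$-linear map $\ell:\mathbb R\to\mathbb Q$ with $\ell(1)=1$ and $\ell(\sqrt2)=0$. For $s\in\mathbb R$, let $\pi_s$ be the unitary representation of $P$ induced from the character $(x,y,t,h)\mapsto e^{is\ell(t)}$ of the discrete group $\Delta$.

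As $s\to0$, the representations $\pi_s$ converge to $L^2(P/\Delta)$ in the Fell topology, by continuity of induction [BHV, Theorem F.3.5]. The limit contains the constants. By property (T), for every sufficiently small $s$ the representation $\pi_s$ has a non-zero $\widetilde S^2$-invariant vector $\xi$.

The element $(z^{-m},z^{-n},m+n\sqrt2)$ of $N$ acts in $\pi_s$ by the scalar $e^{ism}$. So the factor $\mathbb R$ satisfies
$$\pi_s(m+n\sqrt2)\,\xi=e^{ism}\xi\qquad(m,n\in\mathbb Z).$$
Since $\mathbb Z+\sqrt2\,\mathbb Z$ is dense in $\mathbb R$, there is $\lambda\in\mathbb R$ with $\pi_s(t)\xi=e^{i\lambda t}\xi$ for all $t$. Then $e^{i\lambda\sqrt2}=1$ and $e^{i\lambda}=e^{is}$. This is possible for only countably many $s$, a contradiction. This proves (2). ∎
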